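\documentclass{amsart}
\usepackage{amssymb,enumerate}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{openproblem}[lemma]{Open problem}
\newtheorem*{problem}{Problem}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{corC}{Corollary C}
\newtheorem*{corD}{Corollary D}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}
\newtheorem{example}[lemma]{Example}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\balpha}{\boldsymbol{\alpha}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\bg}{\mathbf{g}}
\newcommand{\bk}{\mathbf{k}}
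\newcommand{\bp}{\mathbf{p}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\by}{\mathbf{y}}
\newcommand{\bz}{\mathbf{z}}
\newcommand{\bW}{\mathbf{W}}
\newcommand{\hgt}{\operatorname{ht}}
\newcommand{\dis}{\operatorname{dis}}
\newcommand{\tr}[1]{{}^t\!#1}

\title[Toral rotations and interval exchanges]{Diophantine Toral Rotations and Interval Exchange Transformations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A rotation of the circle is an exchange of two intervals. In dimension $d\ge2$, interval exchange models have been found only for exceptional rotations, such as the Tribonacci rotation. We prove that every Diophantine rotation of the $d$-torus is measurably conjugate to a minimal, uniquely ergodic interval exchange transformation, with a number of intervals bounded in terms of $d$ and the Diophantine exponent. This covers almost every rotation in every dimension, and every minimal rotation by an algebraic vector.

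We renormalize the rotation along a nonstationary sequence of lattice vectors which, infinitely often, runs through a lattice basis. This produces Rokhlin towers whose levels almost tile the torus. The heights of the towers are then generated by a sequence of symmetric integer matrices. On these matrices we superimpose a combinatorial structure, given by Dehn twists on one fixed surface, and this structure defines the interval exchange.

As further applications, every odometer is measurably conjugate to an interval exchange, and every Diophantine linear flow on a torus is measurably conjugate to a translation flow on a compact surface.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{sec:intro}

The rotation $x\mapsto x+\alpha$ of the circle has two classical generalizations. One can keep the group structure and raise the dimension, which leads to the \emph{toral rotations}
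\[
R_{\balpha}:\ \TT^d\to\TT^d,\quad \bz\mapsto\bz+\balpha\qquad(\TT^d=\RR^d/\ZZ^d,\ \balpha\in\RR^d).
\]
One can also keep the dimension and raise the number of pieces. This leads to the \emph{interval exchange transformations}, i.e., to the bijections of $[0,1)$ that are translations on each of finitely many half-open subintervals. We equip both kinds of maps with the Lebesgue measure.

From the generic viewpoint the two classes are far apart. A toral rotation has discrete spectrum, whereas almost every interval exchange with an irreducible permutation that is not a rotation is weakly mixing \cite{AF07}. Nevertheless the classes meet, and this paper is devoted to the following realization problem.

\begin{problem}
Let $d\ge2$. Is almost every rotation of $\TT^d$ measurably conjugate to an interval exchange transformation?
\end{problem}

We show that the answer is affirmative for each $d$.

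\subsection{Interval exchanges with discrete spectrum}
The first example goes back to the 1980s. Arnoux \cite{Arn88} used a Peano curve to relate the interval exchange of Arnoux and Yoccoz \cite{AY81} to the Tribonacci rotation of $\TT^2$ studied by Rauzy \cite{Rau82}. Arnoux and Rauzy \cite{AR91} embedded this example in a family of exchanges of six intervals. For suitable measures on the parameter space, almost every member of this family is measurably conjugate to a rotation of $\TT^2$; this follows by combining \cite{BST19} and \cite{ACFH22}. However, the parameter space is the Rauzy gasket, whose Hausdorff dimension is less than~$2$ \cite{AHS16}. In another direction, Kenyon \cite{Ken19} constructed pseudo-Anosov maps that are almost isomorphic to automorphisms of $\TT^3$. This construction is stationary, and the rotation vectors attached to it are cubic.

A second line of research starts from questions of Veech \cite{Vee84} on the eigenvalues of interval exchanges. Ferenczi, Holton, and Zamboni \cite{FHZ04} answered two of them by constructing exchanges of three intervals with irrational eigenvalues and with discrete spectrum; see also \cite{FZ11,GP06}. If infinitely many intervals are allowed, every aperiodic system can be realized \cite{AOW85}, so the finiteness is essential in our problem.

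To our knowledge, there was no $d\ge2$ for which a set of rotation vectors of positive Lebesgue measure was known to admit interval exchange models.

\subsection{Nonstationary renormalization}
Our starting point is the method of Arnoux, Berth\'e, Minervino, Steiner, and Thuswaldner \cite{ABMST}, which builds on \cite{BST19,BST23}. These authors renormalize a toral rotation along a nonstationary sequence of unimodular matrices, and they superimpose substitutions on the matrices. The projected prefixes of the substitutions form Rauzy fractals, and a tiling by these fractals yields the conjugacy to the rotation. An important observation, see \cite[Theorem~F]{ABMST}, is that \emph{acceleration} produces large entries, and that large entries leave room to choose the combinatorics.

We use this room for a different purpose, namely, to make the substitutions come from Dehn twists on a fixed surface. Two changes are needed. Firstly, our acceleration is unbounded: each step raises the heights of the towers to a power greater than~$1$. This makes it possible to prescribe the heights \emph{exactly} with a bounded number of curves. Secondly, we ask for a tiling only approximately, and only along a subsequence of levels. Between two such levels the lattice bases are abandoned.

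No theorem of \cite{ABMST} enters the proofs. The surfaces and the twists are those of Thurston \cite{Thu88} and Penner \cite{Pen88}. Symmetric integer matrices were realized by curve systems, for another purpose, by Pankau \cite{Pan17}. That rotations have rank one is due to del~Junco \cite{dJ76}; we need towers of a much more special shape.

\subsection{Discussion of the main results}
We write $|\cdot|$ for the maximum norm and $\|\cdot\|$ for the distance to the nearest integer. A vector $\balpha\in\RR^d$ is \emph{Diophantine of exponent} $\tau\ge d$ if there is $c>0$ such that
\begin{equation}\label{eq:dio}
\|\langle\bk,\balpha\rangle\|\ge c\,|\bk|^{-\tau}\qquad(\bk\in\ZZ^d\setminus\{\mathbf0\}).
\end{equation}

\begin{thmA}
Let $d\ge2$ and let $\balpha\in\RR^d$ be Diophantine of exponent $\tau$. Then $R_{\balpha}$ is measurably conjugate to a minimal, uniquely ergodic exchange of at most $5(\lceil1600\,d\tau^2\rceil+2)^3$ intervals.
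\end{thmA}

Almost every vector is Diophantine of exponent $d+1$. Hence $O(d^9)$ intervals suffice for almost every rotation of $\TT^d$. By Liouville's inequality, Theorem~A also applies whenever $1,\alpha_1,\dots,\alpha_d$ are algebraic and rationally independent, whatever the degree of the field they generate.

The interval exchanges are furnished by a general realization result. Roughly speaking, a system has \emph{height type} $(h_n)$ if it has generating Rokhlin towers of heights $h_n$, and if each tower consists of consecutive copies of the previous one up to a summable error; see Definition~\ref{def:type}.

\begin{thmB}
Let $0<\kappa\le1$, and let $(h_n)$ be a sequence of integers $h_n\ge2$ with $h_{n+1}\ge h_n^{1+\kappa}$ for all $n$. Then there is a minimal, uniquely ergodic exchange of at most $5(\lceil4/\kappa\rceil+2)^3$ intervals that has height type $(h_n)$.
\end{thmB}

No arithmetic assumption is made on the heights. The two theorems have the following consequences.

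\begin{corC}
Every odometer is measurably conjugate to a minimal, uniquely ergodic exchange of at most $1080$ intervals.
\end{corC}

\begin{corD}
For $d\ge2$ and Diophantine $\balpha\in\RR^d$, the linear flow on $\TT^{d+1}$ with velocity $(\balpha,1)$ is measurably conjugate to the vertical flow on a compact translation surface.
\end{corD}

Our results do not cover the null set of minimal rotations that are not Diophantine, and we do not claim that the conjugacies are continuous. We return to these points in Section~\ref{sec:conclude}.

\subsection{Outline}
Section~\ref{sec:towers} introduces height types and a tiling condition that forces a system to be a given rotation. In Section~\ref{sec:lattice} we verify this condition for Diophantine vectors, with heights that grow as required in Theorem~B. Section~\ref{sec:twists} is independent of rotations and contains the proof of Theorem~B. The main results are deduced in Section~\ref{sec:proofs}, and Section~\ref{sec:conclude} lists open problems.

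\section{Sequences of towers and toral rotations}\label{sec:towers}

In this section we describe the towers that link the two classes of systems. Section~\ref{subsec:type} contains their definition. In Section~\ref{subsec:tiling} we show that a condition on the heights alone determines the system.

\subsection{Height types}\label{subsec:type}
All systems $(X,T,\mu)$ are invertible measure-preserving maps of Lebesgue probability spaces.

\begin{definition}[Height type]\label{def:type}
Let $(h_n)$ be a sequence of positive integers with $h_{n+1}/h_n\to\infty$. The system $(X,T,\mu)$ has \emph{height type} $(h_n)$ if, for all large~$n$, there are measurable sets $B_n$ and integers $1\le K_n\le h_{n+1}/h_n$ with the following properties.
\begin{enumerate}[\upshape (H1)]
\item The \emph{levels} $T^jB_n$, $0\le j<h_n$, are pairwise disjoint, and their union $X_n$ satisfies $\sum_n\mu(X\setminus X_n)<\infty$.
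\item We have $T^{kh_n}B_{n+1}\subset B_n$ for $0\le k<K_n$, and $\sum_n(1-K_nh_n/h_{n+1})<\infty$.
\item For each measurable set $A$ there are unions $A_n$ of levels of $X_n$ such that $\mu(A\,\triangle\,A_n)\to0$.
\end{enumerate}
\end{definition}

For $x\in T^jB_n$ with $0\le j<h_n$, put $j_n(x)=j$. Let
\[
Z_n=\{x\,:\,x\in X_m\text{ and }j_{m+1}(x)<K_mh_m\text{ for all }m\ge n\}.
\]
By (H1) and (H2), we have $\mu(Z_n)\to1$. Each $x\in Z_n$ has \emph{digits} $k_m(x)$ determined by
\begin{equation}\label{eq:digits}
j_{m+1}(x)=j_m(x)+k_m(x)\,h_m,\qquad0\le k_m(x)<K_m\qquad(m\ge n).
\end{equation}
Moreover, $j_n(Tx)=j_n(x)+1$ holds outside a set whose measure tends to~$0$.

\begin{example}[Odometers]\label{ex:odo}
Suppose that $h_n$ divides $h_{n+1}$ for all $n$. By \eqref{eq:digits}, the sequence $(j_n(x))$ converges almost everywhere in $\varprojlim\ZZ/h_n\ZZ$. Its limit $\pi(x)$ satisfies $\pi(Tx)=\pi(x)+1$ almost everywhere, and $j_n\equiv\pi\pmod{h_n}$ on $Z_n$. In view of (H3), $\pi$ is a measurable conjugacy. Thus every system of this height type is the odometer defined by $(h_n)$.
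\end{example}

\subsection{Tiling implies conjugacy}\label{subsec:tiling}
Let $R_{\balpha}$ be minimal. We associate with it the lattice
\[
\Lambda=\{(q,q\balpha-\bp)\,:\,q\in\ZZ,\ \bp\in\ZZ^d\}\subset\RR\times\RR^d,
\]
which has covolume~$1$. For $\bb=(q,\bz)\in\RR\times\RR^d$, we call $\hgt(\bb)=q$ the \emph{height} and $\dis(\bb)=\bz$ the \emph{displacement} of $\bb$. For $\bb\in\Lambda$ we have $\hgt(\bb)\balpha\equiv\dis(\bb)\pmod{\ZZ^d}$.

\begin{definition}[Asymptotic tiling condition]\label{def:tiling}
Let $\bb_n=(h_n,\bz_n)\in\Lambda$ with $h_n>0$ and $h_{n+1}/h_n\to\infty$. The sequence $(\bb_n)$ satisfies the \emph{asymptotic tiling condition} if the following assertions hold.
\begin{enumerate}[\upshape (T1)]
\item We have $\sum_n(h_{n+1}/h_n)|\bz_n|<\infty$.
\item There is an infinite set $\cN$ such that, for $n\in\cN$, the vectors $\bb_n,\dots,\bb_{n+d}$ form a basis of $\Lambda$, and $\bz_n,\dots,\bz_{n+d-1}$ form a basis of $\RR^d$. If $|\cdot|_n$ denotes the maximum norm with respect to the latter basis, then
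\[
\rho_n:=\sum_{m\ge n+d}\frac{h_{m+1}}{h_m}\,|\bz_m|_n=o\Big(\min_{n\le i<n+d}\frac{h_{i+1}}{h_i}\Big)\qquad(n\in\cN,\ n\to\infty).
\]
\end{enumerate}
\end{definition}

\begin{remark}
The set of sums $\sum_{m\ge n}k_m\bz_m$ with $0\le k_m<K_m$ plays the role of the Rauzy fractal of level $n$. Condition (T1) makes it bounded. Condition (T2) says that, for $n\in\cN$, it is close to the parallelepiped spanned by $K_n\bz_n,\dots,K_{n+d-1}\bz_{n+d-1}$. The proof below shows that its translates by $j\balpha$, $0\le j<h_n$, are then almost disjoint.
\end{remark}

\begin{proposition}\label{prop:conj}
If $(\bb_n)$ satisfies the asymptotic tiling condition, then every system $(X,T,\mu)$ of height type $(h_n)$ is measurably conjugate to $R_{\balpha}$.
\end{proposition}

\begin{proof}
By \eqref{eq:digits} and (T1), the limit $\pi(x)=\lim_nj_n(x)\balpha\in\TT^d$ exists almost everywhere, and
\begin{equation}\label{eq:pi}
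\pi(x)=j_n(x)\balpha+\sum_{m\ge n}k_m(x)\bz_m\qquad(x\in Z_n).
\end{equation}
We have $\pi\circ T=R_{\balpha}\circ\pi$ almost everywhere. Since $R_{\balpha}$ is uniquely ergodic, $\pi$ maps $\mu$ to the Lebesgue measure. It remains to show that each measurable set is a preimage under $\pi$, up to measure zero.

Let $n\in\cN$ be large, and put $\rho=\max\{\rho_n,1\}$ and $D=\lceil4\rho\rceil$. To keep the notation light, we write the indices $n,\dots,n+d$ of $\bb,h,\bz,K$ as $0,\dots,d$. An integer has at most one representation
\begin{equation}\label{eq:rep}
j=l+\sum_{i<d}k_ih_i\qquad(0\le l<h_0,\ 0\le k_i<K_i),
\end{equation}
because $K_ih_i\le h_{i+1}$. Let $\cJ$ be the set of integers \eqref{eq:rep} with $D\le k_i<K_i-D$ for all $i<d$, and write $l=l(j)$. By (H2) and (T2), we have $\#\cJ=(1-o(1))h_d$. For $j\in\cJ$, consider the compact set
\[
Q_j=j\balpha+\{\bz\,:\,|\bz|_n\le\rho\}\subset\TT^d.
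\]
We claim that $Q_j\cap Q_{j'}\ne\emptyset$ implies $l(j)=l(j')$.

Indeed, in this case there is $\bb\in\Lambda$ with $\hgt(\bb)=j-j'$ and $|\dis(\bb)|_n\le2\rho$. Write $\bb=\sum_{i\le d}c_i\bb_i$ with $c_i\in\ZZ$, and $\bz_d=\sum_{i<d}\theta_i\bz_i$. Then $|\theta_i|\le\rho$ and $|c_i+c_d\theta_i|\le2\rho$ for $i<d$, and
\[
j-j'=c_d\Big(h_d-\sum_{i<d}\theta_ih_i\Big)+\sum_{i<d}(c_i+c_d\theta_i)h_i.
\]
As $n$ is large, $\sum_{i<d}h_i\le2h_{d-1}$. Hence $c_d\ne0$ would give $|j-j'|\ge h_d-6\rho h_{d-1}$. This is impossible, since $\cJ\subset[Dh_{d-1},h_d-Dh_{d-1})$. Thus $c_d=0$ and $|c_i|\le2\rho\le D$. If $k_i'$ are the digits of $j'$, then
\[
j=l(j')+\sum_{i<d}(k_i'+c_i)h_i
\]
is a representation of the form \eqref{eq:rep}. The claim follows from uniqueness.

Consequently the sets $C_l=\bigcup_{l(j)=l}Q_j$ are pairwise disjoint. Let $x\in Z_n$ with $j_{n+d}(x)\in\cJ$. Then $l(j_{n+d}(x))=j_n(x)$ by \eqref{eq:digits}, and \eqref{eq:pi} at level $n+d$ gives $\pi(x)\in C_{j_n(x)}$. These points $x$ form a set of measure $1-o(1)$. Therefore each union of levels of $X_n$ differs from the preimage of a union of sets $C_l$ by a set of measure $o(1)$, uniformly in the union. Letting $n\to\infty$ in $\cN$, we conclude by (H3).
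\end{proof}

\section{Sequences of lattice bases for Diophantine vectors}\label{sec:lattice}

We now verify the asymptotic tiling condition. Section~\ref{subsec:gon} collects the tools from the geometry of numbers. The bases required in (T2) are constructed in Section~\ref{subsec:bases} and joined to one sequence in Section~\ref{subsec:join}.

Throughout this section, $d\ge2$, the vector $\balpha$ satisfies \eqref{eq:dio}, and $\gamma=1/(2\tau)\le1/4$. The constants implied by $O$ and $\ll$ depend only on $\balpha$ and~$\tau$.

\subsection{Best approximations and transference}\label{subsec:gon}
For $M\ge1$ let
\[
Q(M)=\min\{|\bk|\,:\,\bk\in\ZZ^d\setminus\{\mathbf0\},\ \|\langle\bk,\balpha\rangle\|\le1/M\}.
\]
This function is nondecreasing. By \eqref{eq:dio} and Dirichlet's theorem,
\begin{equation}\label{eq:Q}
M^{2\gamma}\ll Q(M)\ll M^{1/2}.
\end{equation}
We call $M'$ a \emph{record} if $\|\langle\bk,\balpha\rangle\|=1/M'$ for some $\bk$ with $|\bk|=Q(M')$. For each $M$ there is a record $M'\ge M$ with $Q(M')=Q(M)$.

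\begin{lemma}\label{lem:slow}
There are arbitrarily large $M$ such that $M'=M^{1+\gamma}$ is a record and $Q(M')\le(M'/M)^{3/4}Q(M)$.
\end{lemma}

\begin{proof}
Suppose not. For large $H$, choose a record $H'\ge H$ with $Q(H')=Q(H)$, and put $H_1=H^{1/(1+\gamma)}$. Then
\[
Q(H)=Q(H')>(H')^{\frac34\frac{\gamma}{1+\gamma}}\,Q\big((H')^{1/(1+\gamma)}\big)\ge(H/H_1)^{3/4}Q(H_1).
\]
We iterate this inequality until the argument drops below a fixed bound. This gives $Q(H)\gg H^{3/4}$, contradicting \eqref{eq:Q}.
\end{proof}

We need two classical facts on a lattice of rank $r$ in a normed space; see \cite[Chapters~V and~VIII]{Cas59}. The first is Mahler's transference theorem: if all nonzero vectors of the dual lattice have dual norm at least~$1$, then the lattice contains $r$ linearly independent vectors of norm at most $r!$. The second concerns linearly independent lattice vectors $\bv_1,\dots,\bv_r$ of norm at most $L$. Each point of their span is within distance $rL$ of the lattice, and the lattice has a basis $\bu_1,\dots,\bu_r$ of vectors of norm at most $rL$ with $\bv_1\in\ZZ\bu_1$.

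On $\RR\times\RR^d$ we use the norms $|(q,\bz)|_{(M)}=\max\{|q|/M,\,Q(M)|\bz|\}$. The dual lattice of $\Lambda$ consists of the linear forms
\begin{equation}\label{eq:dual}
a(q,\bz)=q\delta-\langle\bk,\bz\rangle,\qquad\delta=\langle\bk,\balpha\rangle-l\qquad(\bk\in\ZZ^d,\ l\in\ZZ).
\end{equation}
The dual norm of $a$ is $M|\delta|+\sum_i|k_i|/Q(M)$.

\begin{lemma}\label{lem:transfer}
For $M\ge1$, the lattice $\Lambda$ contains $d+1$ linearly independent vectors $\bb$ with $|\bb|_{(M)}\ll1$. For each large $H$, there is $\bb\in\Lambda$ with
\begin{equation}\label{eq:generic}
H/2\le\hgt(\bb)\le2H\qquad\text{and}\qquad|\dis(\bb)|\ll H^{-2\gamma}.
\end{equation}
\end{lemma}

\begin{proof}
By the definition of $Q(M)$, each nonzero form \eqref{eq:dual} has dual norm at least~$1$. This gives the first assertion. Hence $(H,\mathbf0)$ is within $|\cdot|_{(M)}$-distance $O(1)$ of $\Lambda$. Taking for $M$ a small constant multiple of $H$ and using \eqref{eq:Q}, we get \eqref{eq:generic}.
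\end{proof}

\subsection{Bases with rapidly increasing heights}\label{subsec:bases}
A reduced basis of $\Lambda$ need not have rapidly increasing heights. We obtain such heights by working in the kernel of a record linear form.

\begin{proposition}\label{prop:basis}
There are arbitrarily large $M$ for which there exist an integer $N\gg M^{\gamma/(4d)}$ and a basis $\bb_i=(h_i,\bz_i)$, $0\le i\le d$, of $\Lambda$ with the following properties.
\begin{enumerate}[\upshape (i)]
\item We have $h_0\ge M$, $h_{i+1}/h_i=N+O(1)$ for $i<d$, and $h_d=(1+O(1/N))M^{1+\gamma}$.
\item We have $N|\bz_i|\ll M^{-\gamma}$ for $i<d$.
\item The vectors $\bz_0,\dots,\bz_{d-1}$ form a basis of $\RR^d$. The associated maximum norm $|\cdot|_*$ satisfies $|\bz|_*\ll M^{1+\gamma}|\bz|$ for all $\bz\in\RR^d$, and $|\bz_d|_*\le1/2$.
\item For each $H\ge M^{1+\gamma}$ there is $\bb\in\Lambda$ with $H/2\le\hgt(\bb)\le2H$ and $|\dis(\bb)|_*\le1/2$.
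\end{enumerate}
\end{proposition}

\begin{proof}
Take $M$ and $M'$ as in Lemma~\ref{lem:slow}, and put $L=Q(M')/Q(M)$, so that $1\le L\le M^{3\gamma/4}$. Since $M'$ is a record, there is a form $a$ as in \eqref{eq:dual} with $\delta=1/M'$ and $|\bk|=Q(M')$. By the minimality of $|\bk|$, this form is primitive, i.e., $a(\Lambda)=\ZZ$. Its dual norm with respect to $|\cdot|_{(M)}$ is $O(L)$. Let $\Lambda'=\Lambda\cap\ker a$.

We first find a convenient basis of $\Lambda'$. Let $\mathbf c_0,\dots,\mathbf c_d$ be the independent vectors of Lemma~\ref{lem:transfer}, numbered so that $a(\mathbf c_0)\ne0$. The $d$ vectors $a(\mathbf c_0)\mathbf c_i-a(\mathbf c_i)\mathbf c_0$, $1\le i\le d$, are linearly independent, lie in $\Lambda'$, and have norm $O(L)$. Thus each point of $\ker a$ is within distance $O(L)$ of $\Lambda'$. For a constant $C$ and $q=CLM$, the point $(q,\,q\delta\bk/\langle\bk,\bk\rangle)$ lies in $\ker a$ and has norm $CL$. Choosing $C$ large, we obtain $\bv\in\Lambda'$ with $\hgt(\bv)\ge LM$ and $|\bv|_{(M)}\ll L$.

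There is a basis $\bu_1,\dots,\bu_d$ of $\Lambda'$ consisting of vectors of norm $O(L)$ with $\bv\in\ZZ\bu_1$. After changing signs, all $\bu_i$ have nonnegative height. As $d\ge2$, we may put $\bv_0=\bu_2+\bv$, $\bv_1=\bu_1$, and $\bv_i=\bu_{i+1}$ for $2\le i<d$. This is again a basis of $\Lambda'$, and
\[
\hgt(\bv_0)\ge LM,\qquad0\le\hgt(\bv_i)\ll LM,\qquad|\dis(\bv_i)|\ll L/Q(M)\qquad(0\le i<d).
\]

Now set
\[
N=\big\lfloor(M'/\hgt(\bv_0))^{1/d}\big\rfloor,\qquad\bb_0=\bv_0,\qquad\bb_i=\bv_i+N\bb_{i-1}\quad(1\le i<d).
\]
Then $M^{\gamma/4}\ll N^d\le M^{\gamma}/L$, and $\bb_0,\dots,\bb_{d-1}$ is a basis of $\Lambda'$. We have $h_i=(1+O(1/N))N^ih_0$ for $i<d$, and $N^dh_0=(1+O(1/N))M'$. Moreover,
\[
N|\bz_i|\ll N^dL/Q(M)\ll M^{\gamma-2\gamma}\qquad(i<d),
\]
which is (ii).

Each $\bb\in\Lambda$ with $a(\bb)=1$ completes $\bb_0,\dots,\bb_{d-1}$ to a basis of $\Lambda$. It differs from $(M',\mathbf0)$ by an element of $\ker a$. Hence $\det(\bb_0,\dots,\bb_{d-1},(M',\mathbf0))=\pm1$, i.e., $|\det(\bz_0,\dots,\bz_{d-1})|=1/M'$. Together with (ii) and Cramer's rule, this gives $|\bz|_*\ll M'|\bz|$.

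Let $c\ge1$ be an integer. Take $\bb\in\Lambda$ with $a(\bb)=c$, and subtract an element of $\Lambda'$ so that $\dis(\bb)=\sum_{i<d}\theta_i\bz_i$ with $|\theta_i|\le1/2$. The vector $\bb-\sum_{i<d}\theta_i\bb_i$ has displacement $\mathbf0$, and $a$ takes the value $c$ on it. It is therefore equal to $(cM',\mathbf0)$, so that
\[
|\hgt(\bb)-cM'|\le h_{d-1}\ll M'/N.
\]
For $c=1$ we call this vector $\bb_d$, which finishes the proof of (i) and (iii). Taking for $c$ an integer nearest to $H/M'$ proves (iv).
\end{proof}

\subsection{The sequence of heights}\label{subsec:join}

\begin{theorem}\label{th:sequence}
Let $d\ge2$, let $\balpha$ be Diophantine of exponent $\tau$, and put $\kappa=1/(400\,d\tau^2)$. Then there is a sequence $\bb_n=(h_n,\bz_n)$ in $\Lambda$ that satisfies the asymptotic tiling condition, with $h_n\ge2$ and $h_{n+1}\ge h_n^{1+\kappa}$ for all $n$.
\end{theorem}

\begin{proof}
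Note that $\kappa=\gamma^2/(100d)$. Choose values $M_1<M_2<\cdots$ from Proposition~\ref{prop:basis}, with $M_1$ large and with $\log M_{s+1}/\log M_s$ larger than a suitable constant, which we take at least $2/\gamma$. The sequence $(\bb_n)$ is a concatenation of blocks, one for each $s$. While describing the $s$-th block we write $M=M_s$ and use the notation of Proposition~\ref{prop:basis}.

The block starts with the basis given by that proposition. Let $H_0$ be the height of the last vector of this basis, and let $H'$ be the height of the first vector of the next one. Since $\log H'/\log H_0$ is large, there are real numbers $H_0<H_1<\dots<H_p=H'$ with
\[
H_i^{1+2\kappa}\le H_{i+1}\le H_i^{1+4\kappa}\qquad(0\le i<p).
\]
For $0<i<p$ we append a vector with height in $[H_i/2,2H_i]$. It is given by Proposition~\ref{prop:basis}~(iv) if $H_i\le M^{2/\gamma}$, and by \eqref{eq:generic} otherwise. The inequality $h_{n+1}\ge h_n^{1+\kappa}$ holds for these steps because $M$ is large. It holds within the basis because the heights there are at most $M^2$ and $2\kappa<\gamma/(4d)$.

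Call $(h_{n+1}/h_n)|\bz_n|$ the \emph{cost} of the index $n$. A block has three kinds of indices.
\begin{enumerate}[\upshape (a)]
\item The first $d$ indices have cost $O(M^{-\gamma})$, by Proposition~\ref{prop:basis}~(i) and~(ii).
\item There are $O(1)$ indices corresponding to values $H_i\le M^{2/\gamma}$, including $i=0$. They satisfy $|\bz_n|_*\le1/2$ and
\[
h_{n+1}/h_n\ll M^{8\kappa/\gamma}=M^{2\gamma/(25d)}=o(N).
\]
By Proposition~\ref{prop:basis}~(ii), we have $|\bz_n|\ll M^{-\gamma}/N$, so their cost is $O(M^{-\gamma})$.
\item An index corresponding to $H_i>M^{2/\gamma}$ has cost $O(H_i^{4\kappa-2\gamma})=O(H_i^{-\gamma})$. The total cost of these indices is $O(M^{-2})$.
\end{enumerate}
Thus the $s$-th block has total cost $O(M_s^{-\gamma})$, and (T1) follows.

Let $\cN$ be the set of the first indices of the blocks, and let $n\in\cN$ belong to the $s$-th block. The indices of kind (b) in this block contribute $o(N)$ to $\rho_n$. The indices of kind (c), together with all later blocks, have total cost $O(M_s^{-2}+M_{s+1}^{-\gamma})=O(M_s^{-2})$. By Proposition~\ref{prop:basis}~(iii), they contribute $O(1)$ to $\rho_n$. Hence $\rho_n=o(N)$, which is (T2).
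\end{proof}

\section{Sequences of twists and interval exchanges}\label{sec:twists}

This section is devoted to the proof of Theorem~B. In Section~\ref{subsec:grid} we describe a class of interval exchanges that is stable under induction. Section~\ref{subsec:matrices} provides symmetric matrices that generate a prescribed sequence of heights. In Section~\ref{subsec:realize} we superimpose the twists on these matrices, and in Section~\ref{subsec:proofB} we exhibit the towers.

\subsection{Grid exchanges and induction}\label{subsec:grid}
Let $E$ be a finite set of \emph{crossings}, equipped with two permutations $\mathfrak a$ and $\mathfrak b$. The cycles of $\mathfrak a$ are the \emph{horizontal curves}, and those of $\mathfrak b$ are the \emph{vertical curves}. Assign a positive \emph{width} to each curve.

With $\xi\in E$ we associate a rectangle. Its left side $I^{\mathrm h}_\xi$ has the width of the horizontal curve through $\xi$ as its length, and its bottom side $I^{\mathrm v}_\xi$ has the width of the vertical curve through $\xi$ as its length. We glue the right side to $I^{\mathrm h}_{\mathfrak a\xi}$ and the top side to $I^{\mathrm v}_{\mathfrak b\xi}$. Each curve then becomes a cylinder in a flat surface. We say that $I^{\mathrm h}_\xi$ \emph{belongs to} the horizontal curve through $\xi$, and that $I^{\mathrm v}_\xi$ belongs to the vertical one.

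\begin{definition}[Grid exchange]
Let $Y$ be the disjoint union of the sides $I^{\mathrm h}_\xi$ and $I^{\mathrm v}_\xi$, viewed as half-open intervals, oriented downwards and to the right, respectively. The \emph{grid exchange} $S:Y\to Y$ maps the concatenation $I^{\mathrm h}_\xi I^{\mathrm v}_\xi$ by a translation onto the concatenation $I^{\mathrm v}_{\mathfrak b\xi}I^{\mathrm h}_{\mathfrak a\xi}$, for each $\xi\in E$.
\end{definition}

Thus $S$ is the right-continuous first return map to $Y$ of the flow in direction $(1,1)$. The set $Y$ splits into at most $3\#E$ intervals, each of which lies in one side and is translated by $S$ into one side.

The \emph{circumference} of a curve is the sum, over its crossings, of the widths of the other curves through these crossings. The following lemma describes the effect of Dehn twists.

\begin{lemma}\label{lem:twist}
Let $S:Y\to Y$ and $S':Y'\to Y'$ be grid exchanges for the same permutations, with the same widths of the vertical curves. Assume that the width of each horizontal curve $c$ for $S$ exceeds its width for $S'$ by $t(c)$ times its circumference, where $t(c)$ is a positive integer. Embed $Y'$ in $Y$ by keeping the sides $I^{\mathrm v}_\xi$ and the upper parts of the sides $I^{\mathrm h}_\xi$. Then $S'$ is the induced map of $S$ on $Y'$, and the return paths are as follows.
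\begin{enumerate}[\upshape (i)]
\item The points of $Y'\cap I^{\mathrm h}_\xi$ return after one step.
\item Let $\xi$ lie on the horizontal curve $c$. Before returning to $Y'$, the interval $I^{\mathrm v}_\xi$ is translated $t(c)$ times through the sequence of sides $I^{\mathrm h}_{\mathfrak a\xi},I^{\mathrm h}_{\mathfrak a^2\xi},\dots,I^{\mathrm h}_\xi$.
\end{enumerate}
The intervals visited in {\upshape(ii)} partition $Y\setminus Y'$. The same holds with the horizontal and vertical curves interchanged, keeping the right parts of the sides $I^{\mathrm v}_\xi$.
\end{lemma}

\begin{proof}
Cut the cylinder of $c$ into an upper part, which is the cylinder of $c$ for $S'$, and a lower part whose width is $t(c)$ times the circumference. A trajectory of slope~$1$ that enters the lower part through $I^{\mathrm v}_\xi$ winds exactly $t(c)$ times around the cylinder. It then enters the upper part in the same rectangle and at the same horizontal position, and it continues as a trajectory for $S'$. Each point of the lower part lies on exactly one such segment. The finitely many trajectories that hit a corner are covered by right-continuity. The vertical case is symmetric.
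\end{proof}

In terms of substitutions, the induction replaces the letter $I^{\mathrm v}_\xi$ by the word $I^{\mathrm v}_\xi(I^{\mathrm h}_{\mathfrak a\xi}\cdots I^{\mathrm h}_\xi)^{t(c)}$ and fixes the other letters. We call each of the $t(c)$ repetitions a \emph{passage} along~$c$.

\begin{example}
If $E$ has one element, then $S$ is a rotation of the circle. Alternating the two cases of Lemma~\ref{lem:twist} gives the classical continued fraction algorithm and the Sturmian substitutions. The heights then satisfy $h_{n+1}=h_{n-1}+t_nh_n$, so they cannot be prescribed freely. We remove this restriction by passing to a matrix version of the recurrence.
\end{example}

\subsection{Symmetric matrices with prescribed heights}\label{subsec:matrices}
Fix $0<\kappa\le1$, and put $\sigma=\kappa/4$ and $m=\lceil4/\kappa\rceil+1$. From now on, implied constants depend only on $\kappa$. Let $\be_0,\dots,\be_m$ be the standard basis of $\RR^{m+1}$, and let
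\[
\cV=\{\be_i\,:\,0\le i\le m\}\cup\{\be_i+\be_j\,:\,0\le i<j\le m\}.
\]
For a large integer $h$, put $q=\lfloor h^{(1-\sigma)/(m-1)}\rfloor$ and define
\[
g_i=q^{i-1}(q+1)^{m-i}\quad(1\le i\le m),\qquad\bx(h)=(h,g_1,\dots,g_m),\qquad\hat\bx(h)=(0,g_1,\dots,g_m).
\]
Then $q\le h^\sigma$, and $g_i=(1+o(1))h^{1-\sigma}$ as $h\to\infty$. The auxiliary entries $g_i$ are coprime and satisfy the short relations $qg_i=(q+1)g_{i+1}$. This is what allows us to reach arbitrary integers with small coefficients. Inequalities between vectors are meant entrywise.

\begin{lemma}\label{lem:steer}
Let $h$ be sufficiently large, let $h'\ge h^{1+\kappa}$ be an integer, and let $\by\in\ZZ^{m+1}$ have entries in $[0,h]$. Then there are positive integers $t(\bv)$, $\bv\in\cV$, such that the symmetric matrix $P=\sum_{\bv\in\cV}t(\bv)\,\bv\,\tr\bv$ has the following properties.
\begin{enumerate}[\upshape (i)]
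\item $\by+P\bx(h)=\bx(h')$.
\item $0\le h'-t(\be_0)h\ll(h')^{1-\sigma}$.
\item $P\hat\bx(h)\le O\big((h')^{1-\sigma}\big)\be_0+\frac23\hat\bx(h')$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $\bx(h)=(h,\bg)$, $\bx(h')=(h',\bg')$, $\by=(y_0,\by')$, $G=h^{1-\sigma}$, and $G'=(h')^{1-\sigma}$. All terms $o(\cdot)$ refer to $h\to\infty$ and are uniform in $h'$ and $\by$. We have
\begin{equation}\label{eq:sizes}
G'/h\ge h^{2\sigma}\qquad\text{and}\qquad G'/G\ge h^{3\sigma}.
\end{equation}

We use the following rounding principle twice. Suppose that a linear system has an integer solution, and that its homogeneous part has a real solution space spanned by $O(1)$ integer vectors of size at most $\Delta$. Then each real solution is within $O(\Delta)$ of an integer solution. Note that the $m-1$ relations $qg_i=(q+1)g_{i+1}$ give integer vectors $\mathbf r_i$ of size $O(q)$ that span $\bg^\perp$. Since $\gcd(g_1,g_m)=1$, there is $\mathbf f\in\ZZ^m$ with $\langle\mathbf f,\bg\rangle=1$.

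We look for $P$ in the block form $\big(\begin{smallmatrix}P_{00}&\tr\bp\\\bp&R\end{smallmatrix}\big)$, and we start with the first row. Let $p=\lfloor G'/(2h)\rfloor$, and choose $0\le s<h$ with $s\equiv h'-y_0-p\sum_ig_i\pmod h$. By the rounding principle, $\langle\bp',\bg\rangle=s$ has an integer solution of size $O(h/G+q)=O(h^\sigma)$. Put $\bp=(p,\dots,p)+\bp'$. By \eqref{eq:sizes}, we have $p_i=(\frac12+o(1))G'/h>0$. Moreover,
\[
P_{00}=(h'-y_0-\langle\bp,\bg\rangle)/h
\]
is an integer. This settles the first coordinate of (i).

The other coordinates of (i) read $R\bg=\bu$, where $\bu=\bg'-\by'-h\bp$ has entries $u_i=(\frac12+o(1))G'$. This system has the symmetric integer solution
\[
\bu\,\tr{\mathbf f}+\mathbf f\,\tr\bu-\langle\bu,\bg\rangle\,\mathbf f\,\tr{\mathbf f}.
\]
The real symmetric matrices that annihilate $\bg$ are spanned by the matrices $\mathbf r_i\,\tr{\mathbf r_j}+\mathbf r_j\,\tr{\mathbf r_i}$, which have size $O(q^2)$. For each constant $C$, there is a real symmetric solution whose entries off the diagonal all equal $Cq^2$. Its diagonal entries are $(\frac12+o(1))G'/G$, because $q^2\le h^{2\sigma}=o(G'/G)$. Taking $C$ large and rounding, we obtain a symmetric integer solution $R$ with
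\[
1\le R_{ij}\ll q^2\quad(i\ne j)\qquad\text{and}\qquad R_{ii}=(\tfrac12+o(1))G'/G.
\]

Now put $t(\be_i+\be_j)=P_{ij}$ for $i<j$, and $t(\be_i)=P_{ii}-\sum_{j\ne i}P_{ij}$. Then $P=\sum_{\bv}t(\bv)\,\bv\,\tr\bv$. For $i\ge1$ we have $t(\be_i)>0$, since both $p_i$ and $q^2$ are $o(G'/G)$. Furthermore,
\[
h'-t(\be_0)h=y_0+\sum_ip_i(g_i+h)\ll G'.
\]
This gives (ii), and also $t(\be_0)>0$. Finally, $P\hat\bx(h)=(\langle\bp,\bg\rangle,\bu)$ yields (iii).
\end{proof}

\subsection{Realization of the matrices by twists}\label{subsec:realize}
Let $(h_n)$ be as in Theorem~B. Since height types ignore finitely many terms, we may assume that $h_0$ is as large as we wish. Put $\bx_n=\bx(h_n)$, $\hat\bx_n=\hat\bx(h_n)$, and $\varepsilon_n=h_n^{-\sigma}$. Then $\sum_n\varepsilon_n<\infty$, and \eqref{eq:sizes} gives
\begin{equation}\label{eq:gap}
\bx_n\le\varepsilon_n\bx_{n+1}.
\end{equation}
For $n\ge1$, Lemma~\ref{lem:steer} provides positive integers $t_n(\bv)$ and matrices $P_n$ with
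\begin{equation}\label{eq:rec}
\bx_{n+1}=\bx_{n-1}+P_n\bx_n.
\end{equation}
We put $K_n=t_n(\be_0)$, so that
\begin{equation}\label{eq:K}
0\le1-K_nh_n/h_{n+1}\ll\varepsilon_{n+1}.
\end{equation}

The heights are generated from the past. The widths are determined by the future, through the dual recurrence.

\begin{definition}[Width sequence]\label{def:width}
A \emph{width sequence} is a sequence of functions $w_n:\cV\to\RR_{\ge0}$, $n\ge1$, such that, with $\bW_n=\sum_{\bv}w_n(\bv)\bv$,
\begin{gather}
w_n(\bv)=w_{n+2}(\bv)+t_n(\bv)\langle\bv,\bW_{n+1}\rangle\qquad(\bv\in\cV),\label{eq:width}\\
\langle\bW_n,\bx_n\rangle+\langle\bW_{n+1},\bx_{n-1}\rangle=1.\label{eq:mass}
\end{gather}
\end{definition}

\begin{lemma}\label{lem:width}
Width sequences exist. Each width sequence is strictly positive and satisfies $K_nh_nw_{n+1}(\be_0)\ge1-O(\varepsilon_n)$.
\end{lemma}

\begin{proof}
Equation \eqref{eq:width} implies $\bW_n=\bW_{n+2}+P_n\bW_{n+1}$. By \eqref{eq:rec} and the symmetry of $P_n$, the left side of \eqref{eq:mass} is then independent of $n$. Start from $w_k=w_{k+1}=1$, solve \eqref{eq:width} backwards, and normalize by \eqref{eq:mass}. The normalization bounds all values by~$1$, so a diagonal limit as $k\to\infty$ is a width sequence.

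If $w_{n+1}(\bu)>0$ and $\langle\bu,\bv\rangle>0$, then $w_n(\bv)>0$. The graph on $\cV$ defined by $\langle\bu,\bv\rangle>0$ is connected and has a loop at each vertex. Since $w_k\ne0$ for arbitrarily large $k$, all values are positive.

Let $\zeta_n=\langle\bW_n,\hat\bx_n\rangle\le1$. By \eqref{eq:gap} and \eqref{eq:mass}, we have $\langle\bW_{n+2},\bx_n\rangle\le\varepsilon_n$ and $\langle\bW_{n+1},\be_0\rangle\le1/h_{n+1}$. Hence Lemma~\ref{lem:steer}~(iii) gives
\[
\zeta_n=\langle\bW_{n+2},\hat\bx_n\rangle+\langle\bW_{n+1},P_n\hat\bx_n\rangle\le O(\varepsilon_n)+\tfrac23\zeta_{n+1}.
\]
Iterating, we get $\zeta_n\ll\varepsilon_n$. Therefore
\[
h_{n+1}\langle\bW_{n+1},\be_0\rangle=1-\langle\bW_{n+2},\bx_n\rangle-\zeta_{n+1}\ge1-O(\varepsilon_n).
\]
Together with \eqref{eq:width} and \eqref{eq:K}, this yields
\[
h_nw_n(\be_0)\ge K_nh_n\langle\bW_{n+1},\be_0\rangle\ge1-O(\varepsilon_n).
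\]
Applying this with $n+1$ in place of $n$ and using \eqref{eq:K} once more finishes the proof.
\end{proof}

We now fix the combinatorial structure. Let
\[
E=\{(\bu,\bv,i)\,:\,\bu,\bv\in\cV,\ 0\le i\le m,\ u_i=v_i=1\},
\]
so that $\#E=(m+1)^3$. The horizontal curve with label $\bu$ consists of the crossings with first entry $\bu$, and the vertical curve with label $\bv$ consists of those with second entry $\bv$. The cyclic orders on the curves are arbitrary. These two curves have $\langle\bu,\bv\rangle$ crossings in common. In particular, the two \emph{main curves}, which have label $\be_0$, meet in exactly one crossing $o$.

Fix a width sequence. At \emph{stage} $n\ge1$, the horizontal curves are called \emph{active} if $n$ is odd, and the vertical curves are called active if $n$ is even. The other curves are \emph{passive}, and sides inherit these names from the curves they belong to. Let $S_n:Y_n\to Y_n$ be the grid exchange in which the active curve $\bv$ has width $w_n(\bv)$ and the passive curve $\bv$ has width $w_{n+1}(\bv)$. The circumference of the active curve $\bv$ is then $\langle\bv,\bW_{n+1}\rangle$. By \eqref{eq:width} and Lemma~\ref{lem:twist}, we have $Y_{n+1}\subset Y_n$, and $S_{n+1}$ is the induced map of $S_n$ on $Y_{n+1}$.

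Choose positive integers $r_1(I)$, one for each side $I$ of $Y_1$, whose sum over the sides belonging to a curve $\bv$ is $\langle\bv,\bx_1\rangle$ if this curve is active, and $\langle\bv,\bx_0\rangle$ if it is passive. This is possible because $h_0$ is large. Let $T:X\to X$ be the tower over $S_1$ with height $r_1(I)$ above $I$. Thus $X$ consists of $r_1(I)$ copies of each side $I$, the map $T$ sends each copy to the next one, and it acts on the last copy by $S_1$. We identify $Y_1$ with the union of the first copies. By \eqref{eq:mass}, the total length of $X$ is~$1$.

Lay out $X$ as $[0,1)$, placing the copies of each side next to each other in their natural order. Then $T$ is a single translation on the union of all copies of a side but the last. Hence $T$ is an exchange of at most
\begin{equation}\label{eq:count}
2\#E+3\#E=5(m+1)^3
\end{equation}
intervals. Let $\mu$ be the Lebesgue measure on $X$.

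\begin{lemma}\label{lem:stage}
For each $n\ge1$, the return time of $T$ to $Y_n$ has a constant value $r_n(I)$ on each side $I$ of $Y_n$. The sets $T^jI$, $0\le j<r_n(I)$, are intervals that partition $X$, and their maximal length tends to $0$ as $n\to\infty$. The sum of $r_n$ over the sides belonging to the curve $\bv$ is $\langle\bv,\bx_n\rangle$ if this curve is active, and $\langle\bv,\bx_{n-1}\rangle$ if it is passive.
\end{lemma}

\begin{proof}
We use induction on $n$ and Lemma~\ref{lem:twist}. In passing to stage $n+1$, the return time of an active side does not change. The return time of a passive side at a crossing with the active curve $\bv$ increases by $t_n(\bv)\langle\bv,\bx_n\rangle$. By \eqref{eq:rec}, the sum over the passive curve $\bu$ becomes
\[
\langle\bu,\bx_{n-1}\rangle+\sum_{\bv}\langle\bu,\bv\rangle\,t_n(\bv)\langle\bv,\bx_n\rangle=\langle\bu,\bx_{n+1}\rangle.
\]
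Since each return time increases at every second stage, $\min_Ir_n(I)\to\infty$. The length of $I$ is at most $1/r_n(I)$, so it tends to~$0$.
\end{proof}

We refer to the intervals $T^jI$ in this lemma as the \emph{floors} of stage $n$.

\subsection{The towers of the interval exchange}\label{subsec:proofB}
The passages along the main curves furnish the towers of Definition~\ref{def:type}. Since they are aligned at their ends and not at their beginnings, we state the result for the inverse map.

\begin{theorem}\label{th:realize}
The interval exchange $T^{-1}$ has height type $(h_n)$. It is minimal and uniquely ergodic.
\end{theorem}

\begin{proof}
Let $J_n$ be the side at the crossing $o$ that is passive at stage $n$. It is also a side of $Y_{n+1}$, and its length is $w_{n+1}(\be_0)$. Put $s_n=r_{n+1}(J_n)$. By Lemmas~\ref{lem:twist} and~\ref{lem:stage}, the last $K_nh_n$ of the floors $J_n,TJ_n,\dots,T^{s_n-1}J_n$ form $K_n$ consecutive passages along the active main curve, each of duration $h_n$. Define
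\[
B_n=\bigcup_{0\le k<K_n}T^{s_n-1-kh_n}J_n,\qquad X_n=\bigcup_{0\le j<h_n}T^{-j}B_n.
\]
The levels $T^{-j}B_n$ are pairwise disjoint, and $\mu(X_n)=K_nh_nw_{n+1}(\be_0)$. Thus (H1) follows from Lemma~\ref{lem:width}.

The set $B_{n+1}$ consists of the last points of passages along the main curve that is active at stage $n+1$. By Lemma~\ref{lem:twist}, such a passage ends with the side of this curve at $o$, which is $J_n$. Hence $B_{n+1}\subset T^{s_n-1}J_n$, and $T^{-kh_n}B_{n+1}\subset B_n$ for $0\le k<K_n$. Together with \eqref{eq:K}, this is (H2).

All passages that make up $X_n$ visit the same sequence of sides of $Y_n$. Therefore each level $T^{-j}B_n$ is contained in a single floor of stage $n$, and the maximal diameter of the levels tends to~$0$. Since $\mu(X_n)\to1$, each interval is approximated in measure by unions of levels. The same then holds for each measurable set, which is (H3).

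We turn to unique ergodicity. Let $\nu$ be a $T$-invariant probability measure, and let $\nu_n(I)$ be the measure of the side $I$ at stage $n$. If $I$ is passive, then $\nu_{n+1}(I)=\nu_n(I)$. If $I$ belongs to the active curve $\bv$, then Lemma~\ref{lem:twist} shows that $\nu_n(I)-\nu_{n+1}(I)$ equals $t_n(\bv)$ times the total measure of the passive sides at the crossings of this curve. In both cases the difference depends only on the curve to which $I$ belongs. Moreover, $\nu_n(I)\le1/r_n(I)\to0$. Summing the differences, we see that $\nu_n(I)$ itself depends only on the curve. These numbers satisfy \eqref{eq:width} and, by Lemma~\ref{lem:stage}, also \eqref{eq:mass}. They thus form a width sequence, and Lemma~\ref{lem:width} gives $\nu(X_n)\to1$. The levels of $X_n$ have equal $\nu$-measure and small diameter. Choosing points $y_{n,j}\in T^{-j}B_n$, we obtain
\[
\int\varphi\,d\nu=\lim_{n\to\infty}\frac1{h_n}\sum_{j<h_n}\varphi(y_{n,j})\qquad(\varphi\in C[0,1]).
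\]
The right side does not depend on $\nu$, so $\nu=\mu$.

Finally, the curves form a connected system and all $t_n(\bv)$ are positive. Hence, given $n$, for large $k$ the return path of each side of $Y_k$ visits all sides of $Y_n$, and so all floors of stage $n$. Each forward and each backward orbit contains such a return path. Therefore these orbits are dense.
\end{proof}

\section{Proofs of the main results}\label{sec:proofs}

We now combine the arithmetic construction of Section~\ref{sec:lattice} with the geometric one of Section~\ref{sec:twists}.

\begin{proof}[Proof of Theorem~B]
This is Theorem~\ref{th:realize}. The number of intervals is bounded by \eqref{eq:count}, where $m+1=\lceil4/\kappa\rceil+2$.
\end{proof}

\begin{proof}[Proof of Theorem~A]
Let $(\bb_n)$ be the sequence of Theorem~\ref{th:sequence}. Apply Theorem~B to its heights, with $\kappa=1/(400\,d\tau^2)$. By Proposition~\ref{prop:conj}, the resulting interval exchange is measurably conjugate to $R_{\balpha}$.
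\end{proof}

\begin{proof}[Proof of Corollary~C]
An odometer is the addition of $1$ on $\varprojlim\ZZ/h_n\ZZ$, where $h_n$ divides $h_{n+1}$ and $h_n\to\infty$. Passing to a subsequence does not change the system, so we may assume that $h_n\ge2$ and $h_{n+1}\ge h_n^2$. Now apply Theorem~B with $\kappa=1$ and use Example~\ref{ex:odo}. The number of intervals is at most $5\cdot6^3=1080$.
\end{proof}

\begin{proof}[Proof of Corollary~D]
The linear flow is the suspension of $R_{\balpha}$ with constant roof~$1$. By Theorem~A, it is measurably conjugate to the suspension of an interval exchange with the same roof. Take the unit square, identify its vertical sides, and glue its top to its bottom by the interval exchange. This gives a compact translation surface whose vertical flow is that suspension.
\end{proof}

\section{Concluding remarks}\label{sec:conclude}

We close with three questions that our method leaves open.

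The Diophantine condition is used to keep $h_{n+1}\ge h_n^{1+\kappa}$ compatible with (T1). For other vectors, the ratios $h_{n+1}/h_n$ may have to be much smaller than any fixed power of $h_n$ on long stretches. Lemma~\ref{lem:steer} then no longer allows us to prescribe the heights.

\begin{openproblem}
Is every minimal rotation of $\TT^d$ measurably conjugate to an interval exchange transformation?
\end{openproblem}

In the example of Arnoux \cite{Arn88}, the map to the torus is a Peano curve. Our construction discards a set of small measure at each stage, and it gives no information on continuity.

\begin{openproblem}
Is almost every rotation of $\TT^d$ the image of an interval exchange under a continuous map that is one-to-one almost everywhere?
\end{openproblem}

Finally, we have made no attempt to economize on the number of intervals.

\begin{openproblem}
What is the least number $r(d)$ such that almost every rotation of $\TT^d$ is measurably conjugate to an exchange of at most $r(d)$ intervals? In particular, does $r(d)$ tend to infinity?
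\end{openproblem}

\end{document}
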